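\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}
\setlist[enumerate]{label={\normalfont(\roman*)}}
\newtheorem{mainresult}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{^{\mathsf T}}

\begin{document}

\title{Splitting edge-connectivity in finite and infinite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite graph of edge-connectivity $(1+o(1))(a+b)$ is the edge-disjoint union of an $a$-edge-connected and a $b$-edge-connected spanning subgraph. This is the asymptotic form of a conjecture of DeVos.
\end{abstract}

\maketitle

\section{Introduction}

\noindent How much edge-connectivity is lost when the edges of a graph are divided between two spanning subgraphs? Let $f(a,b)$ be the least integer such that every finite $f(a,b)$-edge-connected graph has edge-disjoint spanning subgraphs that are $a$-edge-connected and $b$-edge-connected, respectively. Clearly $f(a,b)\ge a+b$. The tree packing theorem of Tutte~\cite{Tutte} and Nash-Williams~\cite{NW} gives $f(a,b)\le 2(a+b)$, and DeVos~\cite{DeVos} conjectured in 2007 that $f(a,b)\le a+b+2$. A random division of the edges loses little if the connectivity is much larger than the logarithm of the number of vertices~\cite{Karger}, but this gives no bound on~$f$.

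There has been recent progress in the case that one of the two subgraphs is much less connected than the other. Klein, Olver and Yeoh~\cite{KOY} proved Pritchard's conjecture that $f(a,1)=a+o(a)$. They also showed that for every $\eps>0$ there is a $\delta>0$ such that $\lambda$-edge-connected graphs split into a $(1-\eps)\lambda$-edge-connected and a $\delta\lambda$-edge-connected graph, and they put forward a `Proportional Splitting Hypothesis'~\cite[Conjecture~1.3]{KOY}. The strong thin tree theorem~\cite{Thin} implies $f(a,b)\le a+O(b)$. None of these results determines the leading term of $f(a,a)$.

We show that edge-connectivity can be split in any proportion, with a loss of lower order that does not depend on the size of the graph.

\begin{mainresult}\label{thm:main}
There is a constant $C$ with the following property. For all $\lambda\in\N$ and $\alpha\in[0,1]$, the edges of any finite $\lambda$-edge-connected graph can be coloured red and blue so that every cut contains at least $\alpha\lambda-C\lambda^{7/8}$ red edges and at least $(1-\alpha)\lambda-C\lambda^{7/8}$ blue edges. Consequently,
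\[
   a+b\;\le\; f(a,b)\;\le\; a+b+O\big((a+b)^{7/8}\big).
\]
\end{mainresult}

\noindent We do not obtain the additive constant that DeVos conjectured; that question remains open.

Theorem~\ref{thm:main} can be iterated, and the losses are summable. Tree packing needs edge-connectivity $2k\ell$ to provide $k$ edge-disjoint $\ell$-edge-connected spanning subgraphs. The factor~$2$ is needed for $\ell=1$, but it disappears as $\ell$ grows, uniformly in~$k$:

\begin{mainresult}\label{thm:many}
There is a constant $D$ such that, for all $k,\ell\ge1$, every finite graph of edge-connectivity at least $(1+D\ell^{-1/8})\,k\ell$ has $k$ edge-disjoint $\ell$-edge-connected spanning subgraphs.
\end{mainresult}

\noindent Theorem~\ref{thm:main} also extends to the finite cuts of infinite graphs; see Theorem~\ref{thm:infinite}.

Our proof rests on a tree-like decomposition along cuts. Dicks and Dunwoody~\cite{DD}, and later Elbracht, Kurkofka and Teegen~\cite{EKT}, describe the edge-connectivity of a graph by a nested set of bonds, that is, of cuts with connected sides. We use a maximal nested set of cuts, of any size, whose sides contain almost $\lambda/2$ edge-disjoint spanning trees each. The torsos of the resulting decomposition turn out to be expanders, and the connectivity of a colour class can be verified torso by torso. The difficulty is that a single edge may appear in arbitrarily many torsos. We overcome it by colouring the edges in two stages, first by a spectral method and then by iterated rounding.

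Both stages have precursors. The first uses the solution of the Kadison--Singer problem~\cite{MSS} in the form given by Kyng, Luh and Song~\cite{KLS}, the maximum-entropy weights of~\cite{AGMOS}, and an idea of Anari and Oveis Gharan~\cite{AO}: enlarge the Laplacian by a matrix that is small on cuts. The second combines the method of Beck and Fiala~\cite{BF}, Jain's counting argument~\cite{Jain}, and the refinement of matroids from~\cite{LOSZ}. Related rounding methods for cuts appear in~\cite{HKZ,KO}. We do not use the thin tree theorem.

Section~\ref{sec:tools} collects notation and tools. Section~\ref{sec:tree} constructs the decomposition, and Section~\ref{sec:colour} the colouring. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:more} contains the proof of Theorem~\ref{thm:many} and the extension to infinite graphs.

\section{Tools and terminology}\label{sec:tools}

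\noindent Graphs may have parallel edges but no loops, and they are finite until Section~\ref{sec:more}. For disjoint vertex sets $Y,Z$ we write $E(Y,Z)$ for the set of $Y$--$Z$ edges and $e(Y,Z)$ for its size. We write $e(Y)$ for the number of edges inside~$Y$, and $d(Y)$ for the number of edges with exactly one end in~$Y$. A \emph{bundle} is the set of all edges between two given vertices. If $w$ is a real function on a set containing~$F$, then $w(F):=\sum_{e\in F}w(e)$.

\subsection{Dense and sparse sets}

Fix an integer $\tau\ge1$. A non-empty vertex set is \emph{dense} if it induces a graph with $\tau$ edge-disjoint spanning trees; singletons count as dense. By the tree packing theorem~\cite{NW,Tutte}, a set is dense if and only if every partition of it into $n$ classes has at least $\tau(n-1)$ edges between distinct classes. In particular, a dense set stays dense when vertices inside it are identified. A non-empty set is \emph{sparse} if it has no dense subset of size at least~$2$.

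\begin{lemma}\label{lem:dense}
\leavevmode
\begin{enumerate}
\item If $A\subseteq X$ is dense, and $X$ becomes dense when $A$ is contracted, then $X$ is dense.
\item If $Y$ is sparse, then $e(Y)\le\tau(|Y|-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Combine $\tau$ spanning trees of $A$ with $\tau$ spanning trees of the contraction.

(ii) Otherwise choose a minimal non-empty $A\subseteq Y$ with $e(A)>\tau(|A|-1)$. Then $|A|\ge2$. Each class $P$ of a partition of $A$ into $n\ge2$ classes has $e(P)\le\tau(|P|-1)$, so more than $\tau(n-1)$ edges join distinct classes. Thus $A$ is dense, a contradiction.
\end{proof}

We also need a theorem of Stiebitz.

\begin{theorem}[\cite{Stiebitz}]\label{thm:stiebitz}
Every simple graph of minimum degree at least $2q+1$ has two disjoint non-empty vertex sets which both induce subgraphs of minimum degree at least~$q$.
\end{theorem}

\subsection{Weights on matroids}

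Let $M$ be a matroid on $K$ with rank function~$r$, and let $\mu\ge0$. A weighting $w\colon K\to\R_{\ge0}$ is \emph{$\mu$-spanning} in $M$ if
\[
   w(K\setminus A)\ge\mu\,\big(r(K)-r(A)\big)\quad\text{for all }A\subseteq K.
\]
A set $A$ that attains equality is \emph{tight}. When we say that $w$ is $\mu$-spanning in a connected graph, we refer to its cycle matroid. Every cut of the graph then has weight at least~$\mu$.

\begin{lemma}\label{lem:matroid}
\leavevmode
\begin{enumerate}
\item Let $w$ be $\mu$-spanning in $M$. Then the tight sets are closed under unions and intersections, and $w$ is $\mu$-spanning in $M/A$ for every $A\subseteq K$. If $A$ is tight, then $w$ is $\mu$-spanning in $M|A$, and $A$ spans no element of positive weight outside~$A$.
\item If, for some $A\subseteq K$, a weighting is $\mu$-spanning in both $M|A$ and $M/A$, then it is $\mu$-spanning in~$M$.
\end{enumerate}
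\end{lemma}

\begin{proof}
(i) The function $g(A):=w(K\setminus A)-\mu(r(K)-r(A))$ is submodular and non-negative, so its zeros are closed under unions and intersections. The inequalities for $M/A$ are among those for~$M$. Now let $g(A)=0$. The inequality for $B\subseteq A$ in $M|A$ reads $g(B)-g(A)\ge0$. If $A$ spans $e\notin A$, then $0\le g(A\cup\{e\})=-w(e)$.

(ii) For every $B\subseteq K$ we have $r(K)-r(B)\le\big(r(K)-r(A\cup B)\big)+\big(r(A)-r(A\cap B)\big)$.
\end{proof}

The next lemma certifies spanning weightings spectrally. Its proof is the maximum-entropy argument of~\cite{AGMOS}. We write $\preceq$ for the positive semidefinite order. For an edge $e=yz$ we put $b_e:=1_y-1_z$, with an arbitrary sign.

\begin{lemma}\label{lem:frame}
Let a graph on $n\ge2$ vertices have $\tau$ edge-disjoint spanning trees, and let $\eps>0$. Then its edges can be assigned vectors $v_e\in\R^{n-1}$ with $\sum_e v_ev_e\tr=I$ and $\|v_e\|^2\le(1+\eps)/\tau$ such that the following holds. Every weighting $w$ with $\sum_e w(e)v_ev_e\tr\succeq\beta I$, where $\beta\ge0$, is $\beta\tau/(1+\eps)$-spanning.
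\end{lemma}

\begin{proof}
Let $z\le1/\tau$ be the average of the incidence vectors of the $\tau$ trees. The smooth function
\[
   \gamma\mapsto\log\sum_S e^{\gamma(S)}-\langle\gamma,z\rangle ,
\]
where $S$ ranges over all spanning trees, is non-negative. Hence it has points of arbitrarily small gradient. Its gradient is $p-z$, where $p_e$ is the probability that $e$ lies in a random spanning tree $S$ chosen with probability proportional to $e^{\gamma(S)}$. Choose $\gamma$ so that $p_e\le(1+\eps)/\tau$ for all~$e$.

Let $\Lambda:=\sum_e e^{\gamma(e)}b_eb_e\tr$, acting on the vectors with coordinate sum zero, and put $v_e:=e^{\gamma(e)/2}\Lambda^{-1/2}b_e$. Then $\sum_e v_ev_e\tr=I$, and $\|v_e\|^2=p_e$ by Kirchhoff's formula. Given an edge set~$A$, let $\Pi$ be the orthogonal projection onto the orthogonal complement of $\{v_e\mid e\in A\}$. It has rank $n-1-r(A)$. Taking traces, we obtain
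\[
   \beta\,(n-1-r(A))\le\sum_{e\notin A}w(e)\|\Pi v_e\|^2\le\frac{1+\eps}{\tau}\sum_{e\notin A}w(e).\qedhere
\]
\end{proof}

\subsection{Key tool}

The following theorem of Kyng, Luh and Song strengthens that of Marcus, Spielman and Srivastava~\cite{MSS}. All matrix norms are operator norms.

\begin{theorem}[\cite{KLS}]\label{thm:KLS}
Let $\xi_1,\dots,\xi_n$ be independent real random variables with finite support, and let $U_1,\dots,U_n$ be real vectors of the same dimension. Then there are values $x_i$ in the support of $\xi_i$ such that
\[
  \Big\|\sum_i(x_i-\mathbb E\xi_i)\,U_iU_i\tr\Big\|\le 4\,\Big\|\sum_i\operatorname{Var}(\xi_i)\,(U_iU_i\tr)^2\Big\|^{1/2}.
\]
\end{theorem}

We apply it to many systems of vectors at once. A \emph{block} on a finite set $E$ consists of a subset $E_i\subseteq E$ and vectors $v_{i,e}$ ($e\in E_i$) with $\sum_{e\in E_i}v_{i,e}v_{i,e}\tr\preceq I$.

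\begin{lemma}\label{lem:blocks}
Let $\alpha\in(0,1)$ and $u>0$. Suppose we are given finitely many blocks on $E$ such that each element lies in at most $8$ of them and all their vectors have squared norm at most $1/u$. Then there is a map $\chi\colon E\to\{0,1\}$ such that every block satisfies
\[
   \Big\|\sum_{e\in E_i}(\chi(e)-\alpha)\,v_{i,e}v_{i,e}\tr\Big\|\le 16/\sqrt u .
\]
\end{lemma}

\begin{proof}
Let $U_e$ be the concatenation of the vectors $v_{i,e}$, taken to be zero for $e\notin E_i$. Then $\|U_e\|^2\le8/u$, and $\sum_eU_eU_e\tr\preceq8I$ by the Cauchy--Schwarz inequality. Apply Theorem~\ref{thm:KLS} to Bernoulli variables with mean~$\alpha$. Its bound is at most $4\,(\frac14\cdot\frac8u\cdot8)^{1/2}=16/\sqrt u$, and it passes to the diagonal blocks.
\end{proof}

\section{Nested cuts with dense sides}\label{sec:tree}

\noindent In this section $G$ is a $\lambda$-edge-connected graph with at least two vertices, and $1\le\tau\le\lambda/2$.

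A \emph{tree-cut decomposition}~\cite{Wollan} of $G$ consists of a tree $T$ and disjoint, possibly empty, \emph{parts} $V_t$ ($t\in T$) with union~$V(G)$. Every edge of $T$ divides the parts into two groups. The unions of these groups are the \emph{sides} of that edge. The \emph{torso} $\Gamma_t$ is obtained from $G$ by contracting, for each edge of $T$ at~$t$, the side that points away from $t$ to a single \emph{virtual} vertex. Loops are deleted and parallel edges are kept. So the edges of $\Gamma_t$ are edges of~$G$, and $\Gamma_t$ is $\lambda$-edge-connected.

\begin{theorem}\label{thm:tree}
The graph $G$ has a tree-cut decomposition such that
\begin{enumerate}
\item both sides of every edge of $T$ are dense;
\item no torso has a partition into two dense sets of size at least~$2$ each.
\end{enumerate}
\end{theorem}

\begin{proof}
Start with a single part. If a torso has a partition as in~(ii), split its node into two adjacent nodes accordingly. The sides of the new edge are dense by Lemma~\ref{lem:dense}(i), since the virtual vertices stand for dense sets. The two new torsos have at least three vertices each, the other torsos are unchanged, and so is $\sum_t(|\Gamma_t|-2)$. Hence the process ends.
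\end{proof}

Fix such a decomposition. By~(i), the graph $\Gamma_t-w$ has a dense vertex set for every virtual vertex $w$ of~$\Gamma_t$. Property~(ii) is strong because of the following observation.

\begin{lemma}\label{lem:mincut}
In a $\lambda$-edge-connected graph, every minimum cut between two disjoint dense sets has two dense sides.
\end{lemma}

\begin{proof}
Let $X$ be a side of the cut, let $\bar X$ be the other side, and let $A\subseteq X$ be the given dense set. By Lemma~\ref{lem:dense}(i) it suffices to consider partitions $P_0,P_1,\dots,P_n$ of $X$ with $A\subseteq P_0$. Put $U:=X\setminus P_0$. Since $d(P_0)\ge d(X)$, we have $e(U,P_0)\ge e(U,\bar X)$. The number of edges between distinct classes is
\[
   \tfrac12\Big(\sum_{i=1}^n d(P_i)+e(U,P_0)-e(U,\bar X)\Big)\ge\tfrac12\lambda n\ge\tau n.\qedhere
\]
\end{proof}

For each node $t$ we choose a vertex $w_t^*$ of maximum degree in~$\Gamma_t$.

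\begin{lemma}\label{lem:torso}
Every torso $\Gamma_t$ has the following properties.
\begin{enumerate}
\item Of any two disjoint non-empty vertex sets, at least one is sparse.
\item Every sparse set $Y$ satisfies $d(Y)\ge(\lambda-2\tau)|Y|$.
\item If $w\neq w_t^*$, then the sides of any cut of $\Gamma_t-w$ can be named $Y$ and $Z$ so that $Y$ is sparse and $d(Y)\le3\,e(Y,Z)$. Here $d(Y)$ is taken in~$\Gamma_t$.
\item If $m>0$ and $q=\lceil\lambda/m\rceil$, then any $j$ vertices span at most $2qj$ bundles of size at least~$m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:mincut} and Theorem~\ref{thm:tree}(ii),
\begin{equation}\label{eq:trivial}
\text{every minimum cut between disjoint dense sets of $\Gamma_t$ has a side of size~$1$.}
\end{equation}
This implies~(i). Assertion~(ii) follows from Lemma~\ref{lem:dense}(ii), as all degrees are at least~$\lambda$.

(iii) Let $A$ and $B$ be the sides, with $w_t^*\in B$. By~\eqref{eq:trivial}, a minimum cut between $w$ and $w_t^*$ has size~$d(w)$. Hence
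\[
   d(w)\le d(A\cup\{w\})=d(w)+d(A)-2\,e(A,\{w\}),
\]
which gives $d(A)\le2\,e(A,B)$. If $A$ is sparse, take $Y=A$.

Otherwise $B$ is sparse by~(i), and $A$ contains a dense set of size at least~$2$. By~\eqref{eq:trivial}, a minimum cut between that set and $w_t^*$ has size $d(w_t^*)$. So $d(A)\ge d(w_t^*)\ge d(w)$. Then $d(B)\le e(A,B)+d(w)\le3\,e(A,B)$, and we take $Y=B$.

(iv) Consider the simple graph formed by the pairs of vertices joined by at least $m$ edges. If the assertion fails, this graph has a subgraph of minimum degree at least $2q+1$. Theorem~\ref{thm:stiebitz} then yields two disjoint non-empty sets $P$ with $e(P)\ge mq|P|/2\ge\tau|P|$. Neither is sparse, which contradicts~(i).
\end{proof}

Finally, we show that the connectivity of a set of edges can be checked in the torsos.

\begin{lemma}\label{lem:check}
Let $F\subseteq E(G)$ and $a\in\R$. Suppose that, for every node~$t$, the set $F$ has at least $a$ edges in each cut of $\Gamma_t$, and at least $a/2$ edges in each cut of $\Gamma_t-w$ for each virtual vertex~$w$. Then $F$ has at least $a$ edges in each cut of~$G$.
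\end{lemma}

\begin{proof}
We first claim that $F$ has at least $a/2$ edges in each cut of $G[X]$, for every side $X$ of an edge of~$T$. We use induction on the size of the subtree that corresponds to~$X$. Let $t$ be the end of the edge in this subtree, and let $w$ be the virtual vertex of $\Gamma_t$ that stands for $V(G)\setminus X$. If the cut splits the set behind another virtual vertex of~$\Gamma_t$, we apply the induction hypothesis to that set. Otherwise it is a cut of $\Gamma_t-w$.

Now consider a cut of~$G$. If it splits both sides of some edge of~$T$, then it contains $a/2$ edges of $F$ inside each of them. Otherwise, orient each edge of $T$ away from a side that is not split, and let $t$ be a sink. Then our cut is a cut of~$\Gamma_t$.
\end{proof}

\section{Colouring the edges}\label{sec:colour}

\noindent In this section and the next, $\lambda$ is sufficiently large and the constants implied by $O(\cdot)$ are absolute. We put
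\[
  \eps:=\lambda^{-1/8},\qquad \tau:=\lfloor(1-\eps)\lambda/2\rfloor,\qquad m:=\eps^3\lambda,
\]
\[
  u:=\lfloor m/4\rfloor,\qquad \eta:=16/\sqrt u,\qquad q:=\lceil\lambda/m\rceil,\qquad L:=8q+62 .
\]
Then $\eta\le\eps^2/2$ and $3L+1\le m/2$. We fix $\alpha\in[\eps,1-\eps]$, a $\lambda$-edge-connected graph $G$ with at least two vertices, and a decomposition of $G$ as in Theorem~\ref{thm:tree}.

\subsection{Following an edge through the tree}

Choose a root of~$T$. For every other node~$t$, let $X_t$ be the union of the parts at and below~$t$, and let $\rho_t$ be the virtual vertex of $\Gamma_t$ that stands for $V(G)\setminus X_t$. At the root there is no $\rho_t$, and statements about it are void. The remaining virtual vertices of $\Gamma_t$ correspond to the children of~$t$.

The edges of $\Gamma_t$ at $\rho_t$ are the \emph{incoming} edges of~$t$, and the others are its \emph{own} edges. Every edge of $G$ is an own edge of exactly one node, its \emph{top}. It is an incoming edge of all the further nodes on the two downward paths from its top to the parts that contain its ends.

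Let $H_t$ be the set of virtual vertices of $\Gamma_t$ that are joined to $\rho_t$ by at least $\eps\lambda$ edges; at the root, $H_t:=\emptyset$. Let $N_t$ consist of all the vertices of $\Gamma_t$ outside $H_t\cup\{\rho_t\}$. We use these sets to classify edges.
\begin{itemize}
\item An incoming edge $e$ of $t$ is \emph{live} at $t$ if, for every node $s$ strictly between the top of $e$ and~$t$, the vertex of $\Gamma_s$ that contains $X_t$ lies in~$H_s$. Otherwise $e$ is \emph{dead} at~$t$.
\item An edge is \emph{local} to $t$ if it is an own edge of~$t$, or if it is live at $t$ and joins $\rho_t$ to~$N_t$.
\item An edge with top $t$ is \emph{special} if it has an end in~$H_t$, and \emph{ordinary} otherwise.
\end{itemize}

Let $e$ be an edge. On each of its two downward paths, consider the last node at which $e$ is live, or the top of $e$ if the path is trivial. We call these the two \emph{terminal nodes} of~$e$. Then $e$ is local precisely to its top and its terminal nodes. Moreover, $e$ is live at $t$ if and only if exactly one of its terminal nodes lies at or below~$t$.

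\begin{lemma}\label{lem:dead}
At every node, fewer than $\eps\lambda$ edges are dead.
\end{lemma}

\begin{proof}
Among the nodes $s$ which witness that some edge is dead at~$t$, choose the lowest. Every edge that is dead at $t$ has its top strictly above~$s$. Hence it lies in the bundle of $\Gamma_s$ between $\rho_s$ and the vertex containing~$X_t$, and that vertex is not in~$H_s$.
\end{proof}

The \emph{guard graphs} at $t$ are the graphs $\Gamma_t-w$ with at least two vertices, where $w\in\{\rho_t,w_t^*\}$ is virtual. There are at most two of them, and each has $\tau$ edge-disjoint spanning trees. For $x\colon E(G)\to[0,1]$ we define a weighting $x^t$ of the edges of $\Gamma_t$ by
\[
   x^t(e):=\begin{cases}x(e)&\text{if $e$ is local to $t$,}\\ \alpha&\text{otherwise.}\end{cases}
\]
Put
\[
  \mu_1:=(\alpha-\eta)\tau/(1+\eps)\quad\text{and}\quad\mu_2:=(1-\alpha-\eta)\tau/(1+\eps).
\]
Both numbers exceed~$L$.

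We regard a map $\chi\colon E(G)\to\{0,1\}$ as a colouring in which $1$ means red. For the edges $e$ of $\Gamma_t$ we write $\sigma_t(e):=0$ if $e$ is dead at~$t$, and $\sigma_t(e):=\chi(e)-\alpha$ otherwise. The rest of this section is devoted to the following proposition.

\begin{proposition}\label{prop:colour}
There is a colouring $\chi$ such that the following holds in every torso~$\Gamma_t$.
\begin{enumerate}
\item If $B$ is a bundle, or the set of all incoming edges, then $|\sigma_t(B)|\le m+\eps^2|B|$.
\item Let $v\ne\rho_t$ be a vertex. If $B$ is the set of special own edges between $v$ and~$H_t$, or the set of special own edges between $v$ and~$N_t$, then $|\sigma_t(B)|\le m$.
\item If $B$ is the set of ordinary own edges with exactly one end in a vertex set~$Y$, then $|\sigma_t(B)|\le\eps^2\,(d(Y)+\lambda|Y|)$.
\item In every guard graph at~$t$, the weighting $\chi^t$ is $(\mu_1-L)$-spanning and $1-\chi^t$ is $(\mu_2-L)$-spanning.
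\end{enumerate}
\end{proposition}

\subsection{The ordinary edges}

Order $V(G)$ linearly so that every $X_t$ is an interval. The \emph{batch} of a non-root node $t$ consists of the ordinary edges whose top is the parent of $t$ and which have an end in~$X_t$. We order the batch by these ends, breaking ties arbitrarily. Then we cut it into consecutive \emph{chunks} of $u$ edges, except that the last chunk may be smaller.

We define three kinds of blocks on the set of ordinary edges.
\begin{enumerate}[label=(B\arabic*)]
\item Every chunk~$Q$, and every bundle $Q$ of ordinary own edges of a torso, is a block. Its vectors are all equal to the scalar $(|Q|+u)^{-1/2}$.
\item The ordinary own edges of a torso $\Gamma_t$ form a block. Its vectors are $\Lambda_t^{-1/2}b_e$, where $\Lambda_t:=\lambda I+\sum_e b_eb_e\tr$, with the sum taken over these edges.
\item In each guard graph at~$t$, the ordinary edges that are local to $t$ form a block. Its vectors are those which Lemma~\ref{lem:frame} provides for the guard graph.
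\end{enumerate}
All these vectors have squared norm at most $1/u$. An ordinary edge lies in at most two chunks and at most four further blocks at its top. At each of at most two other nodes it is local, and there it lies in at most one guard graph, since it is incoming. So Lemma~\ref{lem:blocks} applies, and we use it to define $\chi$ on the ordinary edges.

Assertion~(iii) of Proposition~\ref{prop:colour} follows by evaluating the bound for (B2) at the vector $\Lambda_t^{1/2}1_Y$. Assertion~(i) for bundles of ordinary own edges follows from~(B1).

Let $x_0$ agree with $\chi$ on the ordinary edges and equal $\alpha$ on the special edges. By (B3) and Lemma~\ref{lem:frame},
\begin{equation}\label{eq:start}
\text{in every guard graph at $t$, \ $x_0^t$ is $\mu_1$-spanning and $1-x_0^t$ is $\mu_2$-spanning.}
\end{equation}

\begin{lemma}\label{lem:ordinary}
Let $B$ be a bundle of $\Gamma_t$ at $\rho_t$, or the set of all incoming edges of~$t$. Then the set $B'$ of ordinary edges in $B$ satisfies $|\sigma_t(B')|\le m/2+\eps^2|B|$.
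\end{lemma}

\begin{proof}
Let $e$ and $e'$ be ordinary incoming edges of~$t$, and suppose that the top $s$ of $e'$ lies strictly below the top of~$e$. As $e'$ is ordinary, the vertex of $\Gamma_s$ containing $X_t$ is not in~$H_s$. So $e$ is dead at~$t$.

Therefore all the ordinary edges that are live at $t$ have the same top, and they belong to a single batch. If there are any, then they are precisely the edges of that batch which have an end in~$X_t$. So the live edges in $B'$ form an interval of a batch. Apart from at most $2u$ edges, this interval is a union of chunks of size~$u$. By~(B1), each such chunk contributes at most $2\eta u$. Hence $|\sigma_t(B')|\le2u+2\eta|B|$.
\end{proof}

\subsection{The special edges}

For a non-root node~$t$, let $S_t$ be the set of special edges that are live at~$t$. We call $S_t$ the \emph{load} of~$t$. The \emph{classes} at a node $t$ are the following sets of special edges local to~$t$:
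\begin{itemize}
\item the two sets in Proposition~\ref{prop:colour}(ii), for each vertex $v\neq\rho_t$ of $\Gamma_t$;
\item for each bundle of $\Gamma_t$ of size at least~$m$, the special edges in it that are local to~$t$.
\end{itemize}

\begin{lemma}\label{lem:special}
The colouring $\chi$ can be extended to the special edges so that Proposition~\ref{prop:colour}\emph{(iv)} holds, every load $S$ satisfies $\big|\chi(S)-\alpha|S|\big|\le L+1$, and every class $Q$ satisfies $\big|\chi(Q)-\alpha|Q|\big|\le L$.
\end{lemma}

\begin{proof}
We move a vector $x\colon E(G)\to[0,1]$ from $x_0$ to an integral vector. An edge is \emph{fractional} if $0<x(e)<1$. Edges that are not fractional keep their value forever; in particular, the ordinary edges do.

\medskip\noindent\emph{The constraints.}
We maintain a list of constraints, all of which $x$ satisfies. Initially the list contains
\[
  \lfloor\alpha|S|\rfloor\le x(S)\le\lceil\alpha|S|\rceil\ \text{ for every load }S,
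  \qquad x(Q)=\alpha|Q|\ \text{ for every class }Q.
\]
In addition, consider a guard graph at $t$, with cycle matroid~$M$, and one of the two colours. For red let $(w,\mu):=(x^t,\mu_1)$, and for blue let $(w,\mu):=(1-x^t,\mu_2)$. For each such pair of a guard graph and a colour we maintain an ordered partition $K_1,K_2,\dots$ of the edges of the guard graph into \emph{layers}. Each layer is either \emph{active} or \emph{retired}. For every active layer $K_i$ the list requires that $w$ be $\mu$-spanning in
\[
   M_i:=\big(M|(K_1\cup\dots\cup K_i)\big)/(K_1\cup\dots\cup K_{i-1}).
\]
Initially there is a single layer, which is active. Then $x_0$ satisfies all the constraints by~\eqref{eq:start}.

\medskip\noindent\emph{The procedure.}
In each step we first move $x$ to a vertex of the polytope defined by the list, keeping the integral coordinates fixed. If $x$ is now integral, we stop.

Otherwise we choose, in each active layer~$K_i$, a maximal chain $A_0\subsetneq\dots\subsetneq A_n=K_i$ of sets that are tight in~$M_i$. The sets $A_j\setminus A_{j-1}$ are the \emph{slices} of the layer. The \emph{variables} of a load or class are its fractional edges. The variables of a slice at $t$ are its fractional edges that are local to~$t$. We then perform one of the following operations.
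\begin{enumerate}[label=(O\arabic*)]
\item If a listed load or class has at most $L$ variables, we remove its constraint from the list.
\item If a slice $A_j\setminus A_{j-1}$ of $K_i$ has between $1$ and $L$ variables, we replace $K_i$ with the three layers $A_{j-1}$, $A_j\setminus A_{j-1}$ and $K_i\setminus A_j$, in this order. We retire the middle one.
\end{enumerate}
In (O2), Lemma~\ref{lem:matroid}(i) shows that $w$ is $\mu$-spanning in all three new minors. So $x$ still satisfies the list.

Suppose that one of the operations is always possible. Each of them removes a load or class, or reduces the total size of the active layers. So the procedure stops with an integral vector~$\chi$. After a load or class has been removed, its value changes by at most~$L$. This gives the asserted bounds for loads and classes. After a layer has been retired, at most $L$ of its weights change, each by at most~$1$. So the final weighting is $(\mu-L)$-spanning in the minor of every layer. By Lemma~\ref{lem:matroid}(ii) it is $(\mu-L)$-spanning in~$M$.

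\medskip\noindent\emph{An operation is always possible.}
Suppose not, and let $\Phi\ne\emptyset$ be the set of fractional edges. As $x$ is a vertex, the constraints that hold with equality, restricted to the coordinates in~$\Phi$, span~$\R^\Phi$.

By Lemma~\ref{lem:matroid}(i) and the maximality of our chains, every tight set of a layer is the union of $A_0$ and some slices. So the tight constraints of a layer are spanned by the incidence vectors of the sets of variables of its slices. Let us refer to the listed classes, and to the slices with at least one variable, as \emph{rows}. Every row belongs to a node and has more than $L$ variables, all of which are local to that node. An edge lies in at most $3$ classes and $4$ slices at any one node. Hence it is a variable of at most $21$ rows.

Choose a maximal set $\mathcal B$ of nodes whose loads are listed, attain one of their two bounds, and are linearly independent on~$\Phi$. Then
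\begin{equation}\label{eq:rank}
   |\Phi|\le|\mathcal B|+\#\{\text{rows}\}.
\end{equation}
We show that the right-hand side is in fact smaller than $|\Phi|$.

Delete from $T$ the edges between the nodes in $\mathcal B$ and their parents. We call the components \emph{regions}. They form a rooted tree, and its non-root regions correspond to the elements of~$\mathcal B$. For a region~$R$, let $p_R$ be the number of terminal nodes of edges in $\Phi$ that lie in~$R$, counted with multiplicity. Thus $\sum_Rp_R=2|\Phi|$. Call a non-root region a \emph{leaf}, a \emph{link} or a \emph{fork} according as it has no, one or at least two child regions. Let $n_0$ be the number of leaves. There are at most $n_0$ forks.

If $R$ is a leaf, then $p_R>L$. Indeed, the load of its highest node has more than $L$ variables, and each of them has a terminal node in~$R$.

If $R$ is a link, then $p_R\ge2$. To see this, compare the loads of the highest nodes of $R$ and of its child region. They differ only in edges with a terminal node in~$R$. They differ on~$\Phi$ by linear independence, and their $x$-values are integers. So they differ in at least two fractional edges.

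It remains to count the rows. Call a non-root node \emph{busy} if it or one of its descendants lies in~$\mathcal B$. Let $j_t$ be the number of busy children of~$t$. Then $\sum_t\max\{j_t-1,0\}\le n_0$. A row at $t$ is \emph{bridging} if one of its variables is an edge of $\Gamma_t$ between two vertices that correspond to busy children. In this case $j_t\ge2$.

Among the bridging rows at $t$ there are at most $2j_t$ classes of the first kind. By Lemma~\ref{lem:torso}(iv) there are at most $2qj_t$ classes of the second kind. Now fix a guard graph at $t$ and a colour, and pick from each bridging slice a variable that joins two busy children. Variables have positive weight. So, by Lemma~\ref{lem:matroid}(i), none of the picked edges is spanned in $M$ by the union of all that precedes its slice, namely the earlier layers and the preceding set of the chain. The picked edges thus form a forest on $j_t$ vertices, and there are at most $j_t-1$ of them. In total there are at most
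\[
   (2q+2)j_t+4(j_t-1)\le(4q+8)(j_t-1)
\]
bridging rows at~$t$, and at most $(4q+8)n_0$ altogether.

Finally, consider a row that is not bridging, at a node $t$ in a region~$R$. Each of its variables either has $t$ as a terminal node, or is an own edge of $t$ that enters a child which is not busy. In both cases it has a terminal node in~$R$. Hence at most $21p_R/L$ such rows belong to nodes of~$R$, and none do if $p_R\le L$.

We now distribute the right-hand side of~\eqref{eq:rank} among the regions. Every region is charged for its non-bridging rows. Every link is charged $1$ more. Every leaf is charged $4q+10$ more, which pays for the leaves, the forks and all the bridging rows. The charge of a leaf is less than $(4q+31)p_R/L=p_R/2$. The charge of a link is $1\le p_R/2$ if $p_R\le L$, and less than $22p_R/L\le p_R/2$ otherwise. The charge of any other region is at most $21p_R/L$, which is less than $p_R/2$ unless $p_R=0$. Either there is a leaf, or there is just one region and it has $p_R>0$. So the total charge is less than $\frac12\sum_Rp_R=|\Phi|$. This contradicts~\eqref{eq:rank}.
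\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:colour}]
Take $\chi$ from Lemma~\ref{lem:special}. We have already established (iii) and~(iv), and (ii) holds since its sets are classes.

Assertion~(i) is trivial for bundles of size less than~$m$, and we have proved it for bundles of ordinary own edges. A bundle of at least $m$ special own edges is a class. So let $B$ consist of incoming edges. By Lemma~\ref{lem:ordinary}, it suffices to show that the live special edges in $B$ contribute at most $3L+1\le m/2$.

If $B$ is the set of all incoming edges, these edges form the load~$S_t$. If $B$ is a bundle of size at least $m$ between $\rho_t$ and~$N_t$, they form a class. If $B$ joins $\rho_t$ to a vertex $c\in H_t$, they are obtained from the load of the child corresponding to $c$ by removing the own edges of $t$ at~$c$, which form two classes. In each case Lemma~\ref{lem:special} gives the bound.
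\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\noindent We keep the setting of Section~\ref{sec:colour} and let $\chi$ be as in Proposition~\ref{prop:colour}. That proposition is symmetric under exchanging the colours together with $\alpha$ and $1-\alpha$. So it is enough to count red edges. Our aim is to verify the hypotheses of Lemma~\ref{lem:check}.

Fix a node~$t$, and omit the subscript $t$ from $\Gamma,\rho,H,N,\sigma$ and~$w^*$. A set $B$ of edges of $\Gamma$ contains at least
\begin{equation}\label{eq:red}
   \alpha|B|+\sigma(B)-\#\{\text{dead edges in }B\}
\end{equation}
red edges. If $B$ is a bundle between $\rho$ and~$H$, then $|B|\ge\eps\lambda$, so Proposition~\ref{prop:colour}(i) gives
\begin{equation}\label{eq:heavy}
   |\sigma(B)|\le2\eps^2|B|.
\end{equation}

\begin{lemma}\label{lem:guard}
Every cut of a guard graph at $t$ has at least $\alpha\lambda/2-O(\eps\lambda)$ red edges.
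\end{lemma}

\begin{proof}
By Proposition~\ref{prop:colour}(iv), the cut has $\chi^t$-weight at least $\mu_1-L=\alpha\lambda/2-O(\eps\lambda)$. On local edges, this weight counts the red edges. Every other edge of the cut is dead or lies in a bundle $B$ between $\rho$ and~$H$. Such a bundle is contained in the cut and has weight $\alpha|B|$. As $\alpha\ge\eps$, we have $\alpha|B|+\sigma(B)\ge(1-2\eps)\alpha|B|$ by~\eqref{eq:heavy}. By~\eqref{eq:red} and Lemma~\ref{lem:dead}, the cut therefore has at least $(1-2\eps)(\mu_1-L)-\eps\lambda$ red edges.
\end{proof}

\begin{lemma}\label{lem:sparsecut}
Let $Y$ and $Z$ be disjoint non-empty sets that cover all the vertices of~$\Gamma$, except possibly one vertex $w\ne\rho$. Suppose that $Y$ is sparse and that $d(Y)\le3\,e(Y,Z)$. Then $E(Y,Z)$ has at least $\alpha\min\{\lambda,e(Y,Z)\}-O(\eps\lambda)$ red edges.
\end{lemma}

\begin{proof}
Put $h:=\lceil1/\eps\rceil$. Suppose first that $E(Y,Z)$ contains at least $h$ bundles between $\rho$ and~$H$. Together they have at least $\lambda$ edges. By \eqref{eq:red}, \eqref{eq:heavy} and Lemma~\ref{lem:dead}, at least $(\alpha-2\eps^2)\lambda-\eps\lambda$ of these are red, and we are done. So we may assume that
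\begin{equation}\label{eq:few}
  |H\cap Y|\le h\ \text{ if }\rho\notin Y,\qquad\text{and}\qquad|H\setminus Y|\le h\ \text{ if }\rho\in Y .
\end{equation}

Call a real number \emph{small} if its absolute value is $O\big(\eps^2(d(Y)+\lambda|Y|)\big)$. Since $Y$ is sparse, at most $d(Y)+\lambda|Y|$ edges have an end in~$Y$. Moreover $hm\le2\eps^2\lambda$. So Proposition~\ref{prop:colour}(i) implies:
\begin{equation}\tag{$*$}
\text{if $B$ is a union of at most $h|Y|$ bundles with an end in $Y$, then $\sigma(B)$ is small.}
\end{equation}

We claim that $\sigma(E(Y,Z))$ is small. By $(*)$, the edges between $Y$ and $w$ have a small sum. It thus suffices to consider the set of all edges with exactly one end in~$Y$. We divide it into three parts.

The ordinary own edges have a small sum by Proposition~\ref{prop:colour}(iii).

The incoming edges have a small sum by $(*)$ if $\rho\notin Y$. If $\rho\in Y$, we obtain them from the set of all incoming edges by removing the bundles between $\rho$ and $Y\setminus\{\rho\}$. Both sets have a small sum, by Proposition~\ref{prop:colour}(i) and~$(*)$.

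It remains to treat the special own edges. These are the own edges with an end in~$H$. If $\rho\notin Y$, we add up the sums in Proposition~\ref{prop:colour}(ii) over all $v\in Y$, which gives at most $2m|Y|$ in absolute value. We then have to subtract twice the sum over the special own edges inside~$Y$. That sum is small by \eqref{eq:few} and~$(*)$.

Now let $\rho\in Y$. The own edges between $Y$ and $H\setminus Y$ have a small sum by \eqref{eq:few} and~$(*)$. The other special own edges leaving $Y$ join $H\cap Y$ to $N\setminus Y$. Their sum is
\[
   \sum_{c\in H\cap Y}\sigma\big(E(\{c\},N)\big)-\sum_{v\in N\cap Y}\sigma\big(E(\{v\},H)\big)+\sigma\big(E(N\cap Y,H\setminus Y)\big).
\]
The first two terms are small by Proposition~\ref{prop:colour}(ii), and the third is small by \eqref{eq:few} and~$(*)$. This proves the claim.

By Lemma~\ref{lem:torso}(ii) we have $\lambda|Y|\le d(Y)/\eps$. Hence $|\sigma(E(Y,Z))|\le C_0\,\eps\,e(Y,Z)$ for an absolute constant~$C_0$. By \eqref{eq:red} and Lemma~\ref{lem:dead}, the set $E(Y,Z)$ has at least $(\alpha-C_0\eps)\,e(Y,Z)-\eps\lambda$ red edges. This implies the assertion if $\alpha\ge C_0\eps$. Otherwise the assertion is trivial.
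\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By taking $C$ large we may assume that $\lambda$ is large. We may also assume that $\eps\le\alpha\le1-\eps$, since otherwise one colour can be used for all the edges. Let $\chi$ be as above, and consider a torso~$\Gamma$.

Every cut of $\Gamma$ has at least $\lambda$ edges, and it has a sparse side by Lemma~\ref{lem:torso}(i). By Lemma~\ref{lem:sparsecut} it has at least $\alpha\lambda-O(\eps\lambda)$ red edges.

Next, let $w$ be a virtual vertex, and consider a cut of $\Gamma-w$. It has at least $\tau$ edges. If $w\in\{\rho,w^*\}$, then Lemma~\ref{lem:guard} applies. Otherwise Lemma~\ref{lem:sparsecut} applies, by Lemma~\ref{lem:torso}(iii). In both cases the cut has at least $\alpha\lambda/2-O(\eps\lambda)$ red edges.

By Lemma~\ref{lem:check}, every cut of $G$ has at least $\alpha\lambda-O(\eps\lambda)$ red edges, and $\eps\lambda=\lambda^{7/8}$. The bound for the blue edges follows by symmetry.

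To bound $f(a,b)$, choose $\lambda=a+b+O((a+b)^{7/8})$ so that $\lambda-2C\lambda^{7/8}\ge a+b$, and take $\alpha:=(a+C\lambda^{7/8})/\lambda$.
\end{proof}

\section{More colours and infinite graphs}\label{sec:more}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $C$ be the constant from Theorem~\ref{thm:main}, and put $D:=80C$. If $D\ell^{-1/8}\ge1$, then the graph has $k\ell$ edge-disjoint spanning trees, and we group them into $k$ subgraphs. So let $D\ell^{-1/8}<1$. We show by induction on $k$ that edge-connectivity at least
\[
   g(k):=k\ell+D\ell^{7/8}\,(k-k^{7/8})
\]
suffices. This is trivial for $k=1$.

For $k\ge2$ put $k_1:=\lfloor k/2\rfloor$, $k_2:=\lceil k/2\rceil$ and $\lambda:=\lceil g(k)\rceil\le2k\ell$. As $k_1\ge k/3$, we have $k_1^{7/8}+k_2^{7/8}-k^{7/8}\ge k^{7/8}/20$. Hence
\[
   \lambda-g(k_1)-g(k_2)\ge4C(k\ell)^{7/8}\ge2C\lambda^{7/8}.
\]
By Theorem~\ref{thm:main}, the graph splits into two spanning subgraphs of edge-connectivity at least $g(k_1)$ and $g(k_2)$. We apply the induction hypothesis to both.
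\end{proof}

Theorem~\ref{thm:main} does not hold verbatim for infinite graphs. Aharoni and Thomassen~\cite{AT} constructed graphs of arbitrarily large finite edge-connectivity that do not even have two edge-disjoint spanning trees. However, since our error term does not depend on the number of vertices, the theorem does hold for their finite cuts.

\begin{theorem}\label{thm:infinite}
Let $\lambda\ge1$ be an integer, let $\alpha\in[0,1]$, and let $G$ be a $\lambda$-edge-connected graph of any cardinality. Then the edges of $G$ can be coloured red and blue so that every finite cut contains at least $\alpha\lambda-C\lambda^{7/8}$ red edges and at least $(1-\alpha)\lambda-C\lambda^{7/8}$ blue edges.
\end{theorem}

\begin{proof}
Each finite cut imposes a closed condition on the compact space $\{0,1\}^{E(G)}$. So it suffices to satisfy any finitely many of these conditions. Let $F$ be the union of the corresponding cuts. Contract every component of $G-F$ and delete the loops. As $G$ is connected and $F$ is finite, the result is a finite $\lambda$-edge-connected graph. Each of the given cuts is a cut of this graph, so Theorem~\ref{thm:main} provides the colouring.
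\end{proof}

\end{document}
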